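\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Quasiminimal groups and division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\newcommand{\K}{\mathbb K}
\newcommand{\hD}{\hat D}
\newcommand{\hE}{\hat E}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\maketitle

\begin{abstract}
We show that quasiminimal groups need not be commutative. For every countable field $k$ there is a division ring with centre $k$ and cardinality $\aleph_1$ whose definable subsets are all countable or co-countable. Its multiplicative group modulo the centre is a quasiminimal, regular group with two conjugacy classes. This answers a question of Pillay and Tanovi\'c. The construction also shows that the ``nonclassical groups'' of Hyttinen, Lessmann and Shelah exist. The groups are measure-stable.
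\end{abstract}

\section{Introduction and preliminaries}

Must a group of dimension one be commutative? Reineke \cite{Reineke} proved that an infinite group is commutative if each of its definable subsets is finite or cofinite. Our subject is what happens when ``finite'' is replaced by a weaker notion of smallness.\\

The question has been asked in three forms. The first concerns {\em quasiminimal} groups, where ``finite'' becomes ``countable''. The second is due to Hyttinen, Lessmann and Shelah \cite{HLS}. They extended Hrushovski's analysis of groups acting on a regular type \cite{Hrushovski} to nonelementary classes, with one alternative which they could not exclude: a noncommutative group carrying a homogeneous pregeometry. They called such a group {\em nonclassical}. The third is the question of Pillay and Tanovi\'c \cite{PT} whether every {\em regular} group is commutative.

The closest earlier work that we know is by Gogacz and Krupi\'nski \cite{GK}. They showed that a counterexample would yield one with a single nontrivial conjugacy class. They also built a group of cardinality $\aleph_1$ with a single nontrivial conjugacy class in which nontrivial elements have countable centralizers, but left the problem itself open. To our knowledge all three forms have remained open.\\

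We settle all three. In section 2 we construct a countable division ring, with prescribed centre, which carries a homogeneous pregeometry (Proposition \ref{countable}). In section 3 we obtain from it a noncommutative quasiminimal division ring, and a simple group which is quasiminimal and regular (Theorem \ref{main}).\\

We have no description of the definable sets in these structures. In its place we use a property which also appears in Pillay's paper \cite{Pillay} on measure-stable groups (Fact 3.6 and Lemma 3.7 there). Finitely many independent translates of a nongeneric set have empty intersection, and the translating elements can be taken in a small model. In \cite{Pillay} this is deduced from $NIP$ and measure-stability. We argue in the other direction. The dimension of the parameters bounds the number of translates needed in one countable group. That bound is first order, so it passes to the saturated model and gives measure-stability.

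Most of the work is in the algebra, which borrows from several places. Defining a pregeometry by derivations follows Ax \cite{Ax} and Kirby \cite{Kirby}. The link between $\Tor_1$ and extension of derivations goes back to Bergman and Dicks \cite{BD}. Our use of $\Tor$ and tensor products is modelled on arguments for group algebras by Jaikin-Zapirain and Linton \cite{JL} and Jaikin-Zapirain \cite{Jaikin}. In particular Lemma \ref{closed} is an analogue of the main step of \cite{Jaikin}, and it ends with Sweedler's coring argument \cite{Sweedler}. Lemma \ref{generic} adapts the method by which Mai, Speicher and Yin \cite{MSY} recognize the free field.\\

We now fix terminology, starting with model theory. Languages are countable, and ``definable'' allows parameters. A group $G$ may have additional structure, and $\bar G$ denotes a large saturated elementary extension. A definable subset of $\bar G$ is {\em left generic} if finitely many of its left translates cover $\bar G$, and similarly on the right.

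\begin{Definition}
(i) An uncountable structure is {\em quasiminimal} if each of its definable subsets is countable or co-countable.

(ii) A countable structure {\em carries a homogeneous pregeometry} if it has an infinite-dimensional pregeometry $\cl$ with the following property. For finite $A$ and $x,y\notin\cl(A)$, some automorphism preserves $\cl$, fixes $A$ pointwise and takes $x$ to $y$.

(iii) A group $G$ is {\em regular} if there is a nonalgebraic, automorphism invariant type $p\in S_1(\bar G)$ such that for every small set $B$ and element $c$, either $c\models p|B$ or $p|B\vdash p|Bc$.
\end{Definition}

Fact 3.1 of \cite{Pillay} lists two conditions which are equivalent under $NIP$. One is that all left translates of some global type are finitely satisfiable in a fixed countable model. The other is that some global left invariant Keisler measure is definable over, and finitely satisfiable in, a countable model. We do not assume $NIP$, and call $G$ {\em measure-stable} when both hold.\\

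We turn to rings. Fix a countable (possibly finite) field $k$. All rings and subrings are $k$-algebras, all homomorphisms and derivations are $k$-linear, and $k$ acts centrally on bimodules. An unadorned $\otimes$ of modules is over $k$. For a subset $A$ of a division ring, $\gen A$ is the division subring it generates. We need the following results of Cohn on firs (free ideal rings). See Chapters 4 and 5 of \cite{Cohn1} and Chapters 2 and 7 of \cite{Cohn2}.

\begin{Fact}\label{cohn}
(i) If division rings $D_1,D_2$ have a common division subring $L$, then the ring coproduct $D_1*_LD_2$ is a fir. It contains $D_1$ and $D_2$, with intersection $L$.

(ii) The tensor ring of a bimodule over a division ring is a fir.

(iii) A fir $R$ embeds in a division ring $U=\gen R$, its universal field of fractions. If a ring homomorphism $R\to R'$ inverts every square matrix over $R$ which is invertible over $U$, then it extends to $U$.

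(iv) Let $f,f'$ be homomorphisms from a ring $R$ to division rings which invert the same square matrices. Then there is an isomorphism $\gen{f(R)}\to\gen{f'(R)}$ taking $f(r)$ to $f'(r)$ for all $r\in R$.
\end{Fact}

\noindent
{\em Commentary.} Write $D_1\circ_LD_2$ for the universal field of fractions $U$ of $D_1*_LD_2$. If $Z$ is a $U$-bimodule, then derivations $\delta_i:D_i\to Z$ which agree on $L$ have a common extension to $U$. Indeed, make $U\oplus Z$ a ring with $Z^2=0$. The maps $a\mapsto(a,\delta_ia)$ give a homomorphism $D_1*_LD_2\to U\oplus Z$. A matrix which is invertible modulo $Z$ is invertible, so (iii) applies.\\

Division rings as in the next lemma also come from Cohn's work.

\begin{Lemma}\label{big}
There is a division ring $\K$ such that:

(i) if $K\subseteq\K$ is a countable division subring, every countable division ring containing $K$ embeds in $\K$ over $K$;

(ii) every isomorphism between countable division subrings of $\K$ is induced by an inner automorphism;

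(iii) every countable division subring of $\K$ is its own double centralizer.
\end{Lemma}
\begin{proof}
Division rings can be amalgamated, by Fact \ref{cohn}. Let $\theta$ be an isomorphism between division subrings of a division ring $F$. Amalgamating two copies of $F$ along $\theta$ extends $\theta$ to an embedding of $F$ into a larger division ring. Repeating this, alternately for the map and its inverse, extends $\theta$ to an automorphism $\sigma$ of some $F'\supseteq F$. It becomes inner in the skew Laurent series ring $F'((t;\sigma))$. So we can take for $\K$ the union of a chain of length $\omega_1$ in which each term deals with all instances of (i) and (ii) arising in earlier terms.

For (iii), let $K$ be countable and $c\in\K\setminus K$. Embed $\gen{K,c}\circ_K\gen{K,c}$ in $\K$ over the first factor. By (ii), some element centralizing $K$ conjugates $c$ to its copy in the second factor, which is not $c$.
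\end{proof}

Finally we recall differentials. For division rings $L\subseteq D$, let $\Omega_{D/L}$ be the kernel of multiplication $D\otimes_LD\to D$, and put $da=a\otimes1-1\otimes a$ and $\Omega_D=\Omega_{D/k}$. The elements $da$ generate the bimodule $\Omega_{D/L}$, and $d$ is universal among derivations of $D$ vanishing on $L$. The kernel of a derivation is a division subring. So $\Omega_{D/\gen{L,A}}$ is the quotient of $\Omega_{D/L}$ by the sub-bimodule generated by $dA$.

If $E\supseteq D$ is a division ring and $M$ is a $D$-bimodule, put $M^E=E\otimes_DM\otimes_DE$. This functor is exact, so $(\Omega_{D/L})^E$ is the kernel of $E\otimes_LE\to E\otimes_DE$. Hence there is an exact sequence
\begin{equation}\label{tower}
0\to(\Omega_{D/L})^E\to\Omega_{E/L}\to\Omega_{E/D}\to0.
\end{equation}

\section{Homogeneous division rings}

We want to call elements of $D$ independent when their differentials are linearly independent. This calls for a division ring of coefficients containing $D\otimes D^{op}$, which must survive amalgamation. We obtain it by keeping $D$ next to a commuting copy of the ring $\K$ of Lemma \ref{big}, fixed from now on.

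\begin{Definition}
A {\em frame} consists of a division ring $\hD\supseteq\K$ and a countable division subring $D$ which centralizes $\K$, such that $\hD=\gen{\K,D}$. An {\em embedding} of frames is an embedding $\hD\to\hE$ over $\K$ which takes $D$ into $E$.
\end{Definition}

We denote a frame simply by $D$. Each division subring $L\subseteq D$ is a subframe, with $\hat L=\gen{\K,L}$. For a countable division subring $K\subseteq\K$ put $D_K=\gen{K,D}$.

\begin{Lemma}\label{disjoint}
The multiplication maps $D_K\otimes_K\K\to\hD$ and $\K\otimes_KD_K\to\hD$ are injective.
\end{Lemma}
\begin{proof}
By symmetry we treat the first. Take a shortest nontrivial relation $\sum u_i\kappa_i=0$, with $\kappa_i\in\K$ and the $u_i\in D_K$ right independent over $K$. We may assume $\kappa_1=1$. If $t\in\K^\times$ centralizes $K$ then it centralizes $D_K$, so $\sum u_i(t\kappa_it^{-1}-\kappa_i)=0$. This relation is shorter, hence trivial. By Lemma \ref{big}(iii) all $\kappa_i$ lie in $K$, a contradiction.
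\end{proof}

In particular $S=S_D=\K\otimes D$ is a subring of $\hD$. Choose an anti-embedding $\iota:D\to\K$. Then $a\otimes b\mapsto a\iota(b)$ embeds $D^e=D\otimes D^{op}$ in $\hD$. We identify $D$-bimodules with left $D^e$-modules. Thus a left $\hD$-vector space is a $D$-bimodule, with $a\xi b=a\iota(b)\xi$. For a $D$-bimodule $M$ put $F(M)=\hD\otimes_{D^e}M$. Let $\partial a=1\otimes da\in F(\Omega_D)$, so that
\[
\partial(ab)=a\,\partial b+\iota(b)\,\partial a.
\]
For $A\subseteq D$ define
\[
\cl(A)=\{b\in D:\partial b\text{ lies in the $\hD$-span of }\partial A\}.
\]
This is a pregeometry, being pulled back from a vector space. Its closed sets are kernels of derivations, so they are division subrings. Two choices of $\iota$ differ by conjugation by an element of $\K$, and this conjugation fixes $D$ pointwise. Hence $\cl$ does not depend on $\iota$, and is preserved by isomorphisms of frames.\\

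By a {\em module} we will mean a left $S$-module. If $M$ is a $D$-bimodule and $N$ is a module, then $M\otimes_DN$ is a module, with $D$ acting on $M$ and $\K$ on $N$. This operation is exact in both variables. Put
\[
\Phi(M,N)=\hD\otimes_S(M\otimes_DN),\qquad H(N)=\Tor_1^S(\hD,N).
\]
Let $\K_\iota$ be the module $\K$ on which $b\in D$ acts as right multiplication by $\iota(b)$. We have natural identifications
\[
\Phi(M,\K_\iota)=F(M),\quad \Phi(M,S)=\hD\otimes_DM,\quad \Phi(D\otimes D,N)=\hD\otimes_\K N.
\]
The module $D\otimes N=S\otimes_\K N$ is free, and $\Omega_D\otimes_DN$ is the kernel of its map onto $N$. This gives an exact sequence
\begin{equation}\label{tor}
0\to H(N)\to\Phi(\Omega_D,N)\to\hD\otimes_\K N\to\hD\otimes_SN\to0.
\end{equation}

\begin{Definition}
(i) A module $N$ is {\em torsion-free} if it embeds in a left $\hD$-vector space, or equivalently if $N\to\hD\otimes_SN$ is injective.

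(ii) The frame $D$ is {\em admissible} if $H(N)=0$ for all torsion-free $N$.

(iii) A $D$-bimodule $M$ is {\em good} if $H(M\otimes_DN)=0$ for all modules $N$.

(iv) A subframe $L$ is {\em strong} in $D$, written $L\le D$, if $\Omega_{D/L}$ is good.
\end{Definition}

\begin{Lemma}\label{basic}
(i) Goodness is preserved by extensions, by direct limits, and by $M\mapsto M^E$ for frames $D\subseteq E$.

(ii) The relation $\le$ is transitive, and each term of a countable $\le$-chain is strong in the union.

(iii) If $D\le E$, then the pregeometry of $E$ restricts to that of $D$.

(iv) If $D$ is admissible, then $k\le D$, and an extension of torsion-free modules is torsion-free.
\end{Lemma}
\begin{proof}
(i) The first two assertions are properties of $\Tor$. For the third, let $N$ be an $S_E$-module. Then $M^E\otimes_EN=S_E\otimes_{S_D}(M\otimes_DN)$, and $S_E$ is free over $S_D$. So
\[
\Tor_1^{S_E}(\hE,M^E\otimes_EN)=\hE\otimes_{\hD}\Tor_1^{S_D}(\hD,M\otimes_DN)=0.
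\]

(ii) follows from (i) and (\ref{tower}).

(iii) Choose $\iota$ on $E$ and restrict it to $D$. Apply $\Phi(-,\K_\iota)$ to (\ref{tower}) with $L=k$. As $\Omega_{E/D}$ is good, the map $\hE\otimes_{\hD}F(\Omega_D)\to F(\Omega_E)$ is injective.

(iv) The module $\Omega_D\otimes_DN$ lies in a free module, so it is torsion-free. Thus $\Omega_D$ is good. A short exact sequence with torsion-free outer terms stays exact under $\hD\otimes_S-$, and a diagram chase gives the second assertion.
\end{proof}

The next lemma is where we use the richness of $\K$.

\begin{Lemma}\label{tensor}
Let $V$ be a left $\hD$-vector space and $N$ a module.

(i) $V\otimes_DN$ is torsion-free. Hence so is $W\otimes_DN$ for every sub-bimodule $W\subseteq V$.

(ii) For $0\ne\xi\in V$, the map $\hD\otimes_\K N\to\Phi(V,N)$ given by $u\otimes n\mapsto u\otimes\xi\otimes n$ is injective.
\end{Lemma}
\begin{proof}
Put $K'=\iota(D)$ and $Q=D_{K'}$. As a bimodule, $V$ is a direct sum of copies of $Q$, and we can take $Q\xi$ to be one of them. So we may replace $V$ by $Q$ and $\xi$ by $1$. Both assertions pass to direct limits in $N$, so assume that $N$ is finitely presented. Then $N=\K\otimes_KN_0$ for some countable division subring $K\subseteq\K$ and some countable left $K\otimes D$-module $N_0$.

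Regard $N_0$ as a $(K,K')$-bimodule by $n\iota(b)=bn$. Put $K''=\gen{K,K'}$. Then $N_0$ embeds in the $K''$-bimodule $K''\otimes_KN_0\otimes_{K'}K''$. The tensor ring of this bimodule is a countable fir, so it embeds in $\K$ over $K''$. We obtain an injective additive map $j:N_0\to\K$ with
\[
j(\kappa bn)=\kappa\,j(n)\,\iota(b)\qquad(\kappa\in K,\ b\in D).
\]
Define $h:Q\otimes_DN_0\to\hD$ by $h(q\otimes n)=j(n)q$. This is $K\otimes D$-linear. It is injective by Lemma \ref{disjoint}, because $Q\otimes_DN_0=N_0\otimes_{K'}Q$ embeds in $\K\otimes_{K'}Q$. Using Lemma \ref{disjoint} again we get embeddings of modules
\[
Q\otimes_DN=\K\otimes_K(Q\otimes_DN_0)\ \longrightarrow\ \K\otimes_K\hD\ \longrightarrow\ \hD\otimes_{D_K}\hD,
\]
where the second arises from $\K\otimes_KD_K\to\hD$ by applying $-\otimes_{D_K}\hD$. This proves (i).

The embedding induces a map $\Phi(Q,N)\to\hD\otimes_{D_K}\hD$. Its composite with the map in (ii) is
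\[
\hD\otimes_KN_0\to\hD\otimes_{D_K}\hD,\qquad u\otimes n\mapsto u\otimes j(n).
\]
This arises by extension of scalars from $D_K\otimes_KN_0\to D_K\otimes_K\K\to\hD$, which is injective by Lemma \ref{disjoint}. This proves (ii).
\end{proof}

Note that $\Phi(M,\hD)$ is a $\hD$-bimodule, by multiplication on the outer factors.

\begin{Lemma}\label{derivation}
Let $D$ be admissible and let $\eta:D\to M$ be a derivation. Then there is a derivation $\delta:\hD\to\Phi(M,\hD)$, vanishing on $\K$, with $\delta a=1\otimes\eta a\otimes1$ for $a\in D$.
\end{Lemma}
\begin{proof}
The derivation $u\mapsto u\otimes1-1\otimes u$ into $\hD\otimes_S\hD$ vanishes on $S$, hence everywhere. So $\hD\otimes_S\hD=\hD$. Since $H(\hD)=0$, the sequence (\ref{tor}) identifies $\Phi(\Omega_D,\hD)$ with $\Omega_{\hD/\K}$, taking $1\otimes da\otimes1$ to $da$. Compose the universal derivation of $\hD$ over $\K$ with the map $\Phi(\Omega_D,\hD)\to\Phi(M,\hD)$ induced by $\eta$.
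\end{proof}

We can now amalgamate. The base is not required to be admissible.

\begin{Lemma}\label{amalgam}
Let $D_1,D_2$ be admissible frames with a common strong subframe $L$. Put $\hE=\hD_1\circ_{\hat L}\hD_2$ and $E=\gen{D_1,D_2}$. Then $E$ is an admissible frame and $D_1,D_2\le E$. If $L=k$, then $\Omega_E=(\Omega_{D_1})^E\oplus(\Omega_{D_2})^E$.
\end{Lemma}
\begin{proof}
Clearly $E$ is a frame. In this proof $\Phi$ and $H$ refer to $E$. Let $P$ be the pushout of $(\Omega_{D_1})^E$ and $(\Omega_{D_2})^E$ over $(\Omega_L)^E$. It is generated by the values of derivations $d_i:D_i\to P$ which agree on $L$. By (\ref{tower}) there is an exact sequence
\begin{equation}\label{pushout}
0\to(\Omega_{D_1})^E\to P\to(\Omega_{D_2/L})^E\to0,
\end{equation}
so $P$ is good by Lemma \ref{basic}. The natural map $P\to E\otimes E$ has image $\Omega_E$.

\vspace{2mm}
\noindent
{\em Claim.} For torsion-free $N$, the induced map $\Phi(P,N)\to\hE\otimes_\K N$ is injective.

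\noindent
{\em Proof of claim.} First let $N=\hE$, and put $Z=\Phi(P,\hE)$. Lemma \ref{derivation} gives derivations $\delta_i:\hD_i\to Z$, vanishing on $\K$, with $\delta_ia=1\otimes d_ia\otimes1$ for $a\in D_i$. They agree on $\K$ and $L$, hence on $\hat L$. By the commentary to Fact \ref{cohn} they extend to a derivation of $\hE$, which gives a bimodule map $\Omega_{\hE/\K}\to Z$. The map in the claim takes the generator $1\otimes d_ia\otimes1$ of $Z$ to $da\in\Omega_{\hE/\K}$. So it has a left inverse.

Taking direct sums, the claim holds for every $\hE$-vector space $V$. If $N\subseteq V$, then $\Phi(P,N)\to\Phi(P,V)$ is injective, because $H(P\otimes_E(V/N))=0$. The claim for $N$ follows.

\vspace{2mm}
Take $N=S_E$ in the claim. Then $\hE\otimes_EP\to\hE\otimes_E(E\otimes E)$ is injective, so $P=\Omega_E$. This gives the last assertion of the lemma. The claim and (\ref{tor}) now show that $E$ is admissible. By (\ref{pushout}), $\Omega_{E/D_1}=(\Omega_{D_2/L})^E$, which is good. Symmetrically $D_2\le E$.
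\end{proof}

The next two lemmas supply strong subframes, and isomorphisms between them.

\begin{Lemma}\label{closed}
Let $D$ be admissible and let $D_0\subseteq D$ be closed. Then the natural map $\Omega_{D/D_0}\to F(\Omega_{D/D_0})$ is injective. Moreover $\gen{D_0,x}\le D$ for every $x\in D\setminus D_0$.
\end{Lemma}
\begin{proof}
Put $V=F(\Omega_{D/D_0})$. This is the quotient of $F(\Omega_D)$ by the span of $\partial D_0$. Let $J$ be the kernel and $W$ the image of $\Omega_{D/D_0}\to V$. Put $C=(D\otimes_{D_0}D)/J$, and let $g\in C$ be the class of $1\otimes1$. Multiplication induces $\varepsilon:C\to D$, with kernel $W$ and $\varepsilon(g)=1$. As $D_0$ is closed, an element $b\in D$ satisfies $bg=gb$ if and only if $b\in D_0$.

Let $W_2$ be the kernel of $\varepsilon\otimes\varepsilon:C\otimes_DC\to D$. There is an exact sequence
\[
0\to W\otimes_DC\to W_2\to W\to0.
\]
Apply $-\otimes_D\K_\iota$. The outer terms become torsion-free by Lemma \ref{tensor}(i), and hence so does the middle term by Lemma \ref{basic}(iv). Therefore $W_2\to F(W_2)$ is injective.

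The bimodule map $D\otimes_{D_0}D\to C\otimes_DC$ given by $a\otimes b\mapsto ag\otimes gb$ takes $\Omega_{D/D_0}$ into $W_2$. An element of $J$ vanishes in $F(\Omega_{D/D_0})$. So its image vanishes in $F(W_2)$, and thus in $W_2$. We obtain a bimodule map
\[
\Delta:C\to C\otimes_DC,\qquad\Delta(g)=g\otimes g.
\]

Suppose $J\ne0$. Then there are $a_0,\dots,a_n\in D$, right independent over $D_0$, such that $a_0g,\dots,a_ng$ are right dependent over $D$. Take $n$ least. Multiplying on the left we may assume $a_0=1$. Then $a_1g,\dots,a_ng$ are independent, and $g=\sum_{i\ge1}a_igb_i$ for some $b_i\in D$. Hence
\[
\sum_{i\ge1}a_ig\otimes gb_i=\Delta(g)=g\otimes g=\sum_{i\ge1}a_ig\otimes b_ig.
\]
So $gb_i=b_ig$, that is $b_i\in D_0$, for each $i$. Applying $\varepsilon$ to the expression for $g$ gives $1=\sum_{i\ge1}a_ib_i$, contrary to the independence of the $a_i$. Thus $J=0$.

Now let $x\notin D_0$ and $L=\gen{D_0,x}$. The image $\xi$ of $dx$ in $V$ is nonzero. Since $D^e\subseteq\hD$, the map $a\otimes b\mapsto a\xi b$ is injective, and we have an exact sequence
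\[
0\to D\otimes D\to W\to\Omega_{D/L}\to0.
\]
For any module $N$ we have $H(W\otimes_DN)=0$, by Lemma \ref{tensor}(i) and admissibility. So $H(\Omega_{D/L}\otimes_DN)$ is the kernel of $\hD\otimes_\K N\to\Phi(W,N)$. This kernel is zero by Lemma \ref{tensor}(ii).
\end{proof}

\begin{Lemma}\label{generic}
Let $D$ be admissible, $D_0\subseteq D$ closed, and $x,y\in D\setminus D_0$. Then there is an isomorphism of frames $\gen{D_0,x}\to\gen{D_0,y}$ which fixes $D_0$ pointwise and takes $x$ to $y$.
\end{Lemma}
\begin{proof}
Apply Lemma \ref{derivation} to the derivation $D\to F(\Omega_{D/D_0})$. We get a derivation $\delta$ of $\hD$ which vanishes on $\hD_0$. By Lemma \ref{tensor}(ii) with $N=\hD$, for $u_j,v_j\in\hD$ we have
\begin{equation}\label{free}
\sum_j u_j\,\delta(x)\,v_j=0\quad\Longrightarrow\quad\sum_j u_j\otimes v_j=0\ \text{ in }\hD\otimes_\K\hD.
\end{equation}

Let $R$ be the ring obtained from $\hD_0$ by freely adjoining an element $z$ which commutes with $\K$. By Fact \ref{cohn}(iv) and symmetry, it suffices to show that for a square matrix $A(z)$ over $R$, if $A(y)$ is invertible then so is $A(x)$.

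We use Higman's linearization trick. By adding a row and a column, an entry $r+st$ can be replaced by the block $\left(\begin{smallmatrix}r&s\\-t&1\end{smallmatrix}\right)$, without affecting invertibility under any homomorphism. So it is enough to treat matrices
\[
A(z)=A_0+BzC,
\]
where $A_0,B,C$ are over $\hD_0$, of sizes $n\times n$, $n\times m$ and $m\times n$. Take a counterexample of this form with $n$ least.

Choose a nonzero row $u$ and a nonzero column $v$ over $\hD$ with $uA(x)=0$ and $A(x)v=0$. Apply $\delta$ to the second equation and multiply on the left by $u$. This gives $uB\,\delta(x)\,Cv=0$. By (\ref{free}), $\sum_j(uB)_j\otimes(Cv)_j=0$.

For $P\in GL_m(\K)$, replacing $B,C$ by $BP,P^{-1}C$ does not change $A(z)$. So we may assume that the nonzero entries of $uB$ are right independent over $\K$. Then for each $j$, either $(uB)_j=0$ or $(Cv)_j=0$. Splitting the indices accordingly,
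\[
A(z)=A_0+B_1zC_1+B_2zC_2,\qquad uB_1=0,\quad C_2v=0.
\]

Recall that the left and right kernels of a matrix over $\hD_0$ have bases over $\hD_0$. Let the columns of $T$ be such a basis for the right kernel of $C_2$. There is at least one column, as $v\ne0$. We have $uA_0T=uA(x)T=0$. Let the rows of $U$, say $s$ in number, be such a basis for the left kernel of the block matrix $(B_1\ \ A_0T)$. Then $u=u'U$ for some $u'\ne0$, and $UA(z)T=0$.

Complete $T$ to an invertible matrix $(T'\ \ T)$ over $\hD_0$, and put $A'(z)=UA(z)T'$. This has $s\ge1$ rows and fewer than $n$ columns. The rows of $A'(y)$ are left independent, because those of $UA(y)(T'\ \ T)=(A'(y)\ \ 0)$ are. So some $s$ columns of $A'(y)$ form an invertible matrix. The same columns of $A'(x)$ do not, since $u'A'(x)=0$. As $s<n$, this contradicts the choice of $n$.
\end{proof}

Putting these lemmas together gives the result of this section.

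\begin{Proposition}\label{countable}
There is a countable division ring $D$ with centre $k$ which carries a homogeneous pregeometry. The closed sets are division subrings containing $k$, and any two elements of $D\setminus k$ are conjugate.
\end{Proposition}
\begin{proof}
Let $t$ be a central indeterminate. Then $k(t)\subseteq\K(t)$ is a frame. It is admissible, because $\K(t)$ is an Ore localization of $\K\otimes k(t)$ and hence flat over it. Also $\partial t\ne0$, since its image in $F(k(t)\otimes k(t))=\K(t)$ is $t-\iota(t)\ne0$.

Lemma \ref{amalgam} gives two ways to enlarge an admissible frame $D'$ to an admissible $E\ge D'$.

(a) Amalgamate $D'$ with $k(t)$ over $k$. This adds an element outside $\cl(D')$.

(b) Given an isomorphism $\theta$ between strong subframes of $D'$, amalgamate two copies of $D'$ along $\theta$. This extends $\theta$ to an isomorphism from $D'$ onto a strong subframe of $E$.

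We build a chain $D^0\le D^1\le\cdots$ of admissible frames, starting from $k(t)$. At each stage we keep a finite list of isomorphisms between strong subframes. By Lemma \ref{basic}, strong subframes remain strong along the chain, and the pregeometries are compatible. A {\em task} is a triple $(A,x,y)$ from some $D^n$, with $A$ finite and $x,y\notin\cl(A)$. Each $D^n$ has countably many tasks, so we can schedule them in such a way that every task is eventually taken up.

At stage $n$ we take up one task $(A,x,y)$ in $D^n$. Lemmas \ref{closed} and \ref{generic}, applied to $\cl(A)$, give an isomorphism between strong subframes which fixes $A$ and takes $x$ to $y$. Add it to the list. Apply (b) to each map on the list and then to its inverse, so that all domains and images contain $D^n$. Finally apply (a), and call the result $D^{n+1}$.

Let $D$ be the union. By Lemma \ref{basic} its pregeometry restricts to that of each $D^n$. It has infinite dimension by (a). Each map on the list has grown to an automorphism of the frame $D$, which preserves $\cl$. So the pregeometry is homogeneous.

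Let $a,b\in D\setminus k$, and choose $x\notin\cl(a,b)$. Suppose that $c=xax^{-1}$ lies in $\cl(a,b)$. Applying $\partial$ to $xa=cx$ shows that $(\iota(a)-c)\partial x$ is in the span of $\partial a$ and $\partial b$. So $\iota(a)=c$. This means $1\otimes a=c\otimes1$ in $D^e$, which is impossible as $a\notin k$. Thus $xax^{-1}\notin\cl(a,b)$, and in particular $a$ is not central. Likewise $xbx^{-1}\notin\cl(a,b)$. So some automorphism $\sigma$ fixes $a$ and takes $xax^{-1}$ to $xbx^{-1}$. Then $\sigma(x)a\sigma(x)^{-1}=xbx^{-1}$, and $a$ is conjugate to $b$.
\end{proof}

\section{Measure-stable groups of dimension one}

We now pass from automorphisms to definable sets. Results of the following kind are known. See \cite{PT} for the relation between homogeneous pregeometries and regular types, and Haykazyan \cite{Haykazyan} for the construction of quasiminimal models from definable regular types. We give a direct proof, along the lines indicated in the introduction.

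\begin{Theorem}\label{transfer}
Let $G$ be a countable group, possibly with additional structure, which carries a homogeneous pregeometry.

(i) The left generic and right generic definable subsets of $\bar G$ coincide, and form a complete type $p$. This type is invariant under translations, definable over $\emptyset$, and finitely satisfiable in $G$. In particular $G$ is measure-stable.

(ii) $G$ is regular.

(iii) $G$ has a quasiminimal elementary extension of cardinality $\aleph_1$, in which nongeneric formulas over $G$ have no new solutions.
\end{Theorem}

An element outside the closure of a finite set $A$ is moved by an automorphism fixing $A$. So closed sets are definably closed, and in particular are subgroups. Fix an independent sequence $a_0,a_1,\dots$ in $G$. For a parameter-free formula $\phi(x,y)$ with $y$ of length $n$, let $\phi^*(y)$ say that $\phi(a_i,y)$ holds for at least $n+1$ of the indices $i\le2n$.

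\begin{Lemma}\label{translates}
Let $b\in G^n$ and $X=\phi(G,b)$. If $\phi^*(b)$ fails, then $X\subseteq\cl(b)$. If $\phi^*(b)$ holds, then $G\setminus X\subseteq\cl(b)$ and
\[
G=\bigcup_{i\le n+1}a_i^{-1}X=\bigcup_{i\le n+1}Xa_i^{-1}.
\]
\end{Lemma}
\begin{proof}
By homogeneity, $\phi(x,b)$ has constant truth value outside $\cl(b)$. At most $n$ of the $a_i$ lie in $\cl(b)$, so this value is that of $\phi^*(b)$. Given $g\in G$, some $a_i$ with $i\le n+1$ lies outside $\cl(b,g)$. Then $a_ig$ and $ga_i$ lie outside $\cl(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
(i) The finite-dimensional subsets of $G$ form a proper ideal, invariant under left and right translations. By Lemma \ref{translates}, the sets $\phi(G,b)$ for which $\phi^*(b)$ holds therefore form a translation invariant ultrafilter on the definable subsets of $G$. This fact, and the covering assertion of the lemma, are expressed by first order sentences with parameters among the $a_i$. These sentences hold in $\bar G$. So
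\[
p=\{\phi(x,b):b\in\bar G,\ \models\phi^*(b)\}
\]
is a complete, definable, translation invariant type, all of whose formulas are left and right generic. Each of these formulas is satisfied by some $a_i$.

Conversely, a left or right generic set has a translate in $p$, so it is itself in $p$. Hence $p$ is automorphism invariant. Being definable, it is definable over $\emptyset$. From now on we replace each $\phi^*$ by an equivalent parameter-free formula.

(ii) The type $p$ is nonalgebraic, as $G$ is infinite. Suppose that $c$ does not realize $p|B$, and that $e$ realizes $p|B$ but not $p|Bc$. Then there are parameter-free formulas $\theta(x,y)$ and $\psi(x,z,y)$, and a tuple $b$ from $B$, such that
\[
\models\theta(c,b)\wedge\neg\theta^*(b)\wedge\psi(e,c,b)\wedge\neg\psi^*(c,b).
\]
Let $\chi(x,y)$ be the formula $\exists z\,(\theta(z,y)\wedge\neg\psi^*(z,y)\wedge\psi(x,z,y))$. If $b'$ is in $G$ and $\theta^*(b')$ fails, then Lemma \ref{translates}, used twice, gives $\chi(G,b')\subseteq\cl(b')$. So the sentence $\forall y\,(\neg\theta^*(y)\to\neg\chi^*(y))$ holds in $G$, and hence in $\bar G$. Thus $\chi(x,b)\notin p$. But $e$ satisfies $\chi(x,b)$, a contradiction.

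(iii) We first show that every countable $G'\succeq G$ has a proper countable elementary extension in which no nongeneric formula over $G'$ gains a solution. Let $e\models p|G'$. By the omitting types theorem it suffices to show, for each nongeneric $\theta(z)$ over $G'$, that the partial type
\[
\{\theta(z)\}\cup\{z\ne g:g\in G'\}
\]
is not isolated over $G'e$. So let $\psi(x,z)$ be over $G'$, and suppose that $\psi(e,z)$ implies $\theta(z)$ and is satisfied by $c$. By (ii), $e\models p|G'c$, so $\psi(x,c)\in p$. As $p$ is definable over $\emptyset$, there is $g\in G'$ with $\psi(x,g)\in p$. Then $\psi(e,g)$ holds, so $\psi(e,z)$ does not isolate the partial type.

Iterate this to obtain a continuous elementary chain of length $\omega_1$ starting at $G$. Any formula over the union is over some countable term of the chain. Either it or its negation is nongeneric, and so has all its solutions in that term.
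\end{proof}

Our main result follows.

\begin{Theorem}\label{main}
Let $k$ be a countable field.

(i) There is a quasiminimal division ring $D^*$ of cardinality $\aleph_1$ with centre $k$. In particular $D^*$ is not commutative.

(ii) The pure group $(D^*)^\times/k^\times$ is quasiminimal, regular and measure-stable. It has exactly two conjugacy classes, so it is simple and not commutative.

(iii) This group has a countable elementary subgroup which carries a homogeneous pregeometry. So nonclassical groups exist.
\end{Theorem}
\begin{proof}
Take $D$ from Proposition \ref{countable}. Apply Theorem \ref{transfer}(iii) to its additive group, with multiplication as additional structure, and let $D^*\succ D$ be the result. The centre $k$ of $D$ has infinite additive index, so the formula defining it is nongeneric and gains no solutions. This proves (i).

The closed subsets of $D$ are division subrings containing $k$, so $\cl$ induces an infinite-dimensional pregeometry on $G=D^\times/k^\times$. Automorphisms of $D$ act on $G$, so this pregeometry is homogeneous. By Theorem \ref{transfer} the pure group $G$ is regular and measure-stable, and by Proposition \ref{countable} it has two conjugacy classes. These properties pass to its elementary extension $G^*=(D^*)^\times/k^\times$. Finally $G^*$ has cardinality $\aleph_1$, and the preimage of a definable subset of $G^*$ is definable in $D^*$. So $G^*$ is quasiminimal.
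\end{proof}

By Hrushovski's analysis \cite{Hrushovski}, no definable group in a stable theory acts definably and $4$-transitively on a strongly minimal set. The analogous statement for quasiminimal structures also fails.

\begin{Remark}
Take $k=\mathbb F_2$. The group $PGL_2(D^*)$ acts definably and $3$-transitively on the quasiminimal set $D^*\cup\{\infty\}$. The stabilizer of $0,1,\infty$ contains all conjugations, and these are transitive on $D^*\setminus\{0,1\}$. So the action is $4$-transitive.
\end{Remark}

We have produced quasiminimal examples only in cardinality $\aleph_1$, and we do not know whether there are examples in every uncountable cardinality.

\end{document}
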